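\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{move}[theorem]{Move}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\spin}{\mathrm{spin}}
\DeclareMathOperator{\Arf}{Arf}
\DeclareMathOperator{\fq}{fq}

\title[Concordance of surfaces without dual spheres]{Concordance of Surfaces in 4-Manifolds without Dual Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify surfaces in a compact 4-manifold $X$ up to concordance, with no hypothesis on dual spheres, fundamental groups, genus or number of components. To a surface we associate a Pontryagin--Thom map from $X$ to a space built from the normal bundle and an algebraic closure of the group of the complement. Two 2-spheres, or two links of 2-spheres, are concordant if and only if these maps are homotopic. For other surfaces an Arf invariant of the homotopy must also vanish. The same statement without the closure classifies surfaces up to isotopy after connected sum of $X$ with copies of $S^2\times S^2$. The Freedman--Quinn invariant arises as one of the obstructions to finding the homotopy.
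\end{abstract}

\maketitle

\section{Introduction}

This paper gives a necessary and sufficient condition for two surfaces in a 4-manifold to be concordant. By work of Freedman--Quinn \cite{FQ}, Stong \cite{Stong} and Klug--Miller \cite{KM21}, two homotopic 2-spheres, one of which has a framed immersed dual sphere, are concordant exactly when their Freedman--Quinn invariant vanishes. The dual sphere makes the meridian nullhomotopic in the complement, and this supplies the disks needed for ambient surgery. We remove the dual sphere, together with all restrictions on the surface. The complete invariant turns out to be the homotopy class of a single map, up to an Arf invariant that is absent for spheres.

Manifolds and embeddings are smooth. Throughout, $X$ is a compact connected 4-manifold and $\Sigma$ is a compact surface. Either may be nonorientable or have boundary, and $\Sigma$ may be disconnected. A \emph{surface in $X$} is a neat embedding $F:\Sigma\to X$. We write $E$ for its exterior, $G=\pi_1(E)$, and $N$ for the kernel of $G\to\pi_1(X)$, which is normally generated by the meridians. When two surfaces $F_0,F_1$ are compared, they agree near $\partial\Sigma$, and these symbols carry subscripts.

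Earlier work is reviewed in \S\ref{sec:motivation}, and the invariant is constructed in \S\ref{sec:invariant}. The concordance classification is proved in \S\ref{sec:concordance} and the stable isotopy classification in \S\ref{sec:stable}. In \S\ref{sec:links} we make the answer explicit for links in simply-connected spin 4-manifolds. Examples and open questions occupy \S\ref{sec:examples} and \S\ref{sec:questions}.

\begin{definition}
Surfaces $F_0,F_1$ are \emph{concordant} if there is a neat embedding $\Sigma\times I\to X\times I$ that equals $F_i\times\{i\}$ on $\Sigma\times\{i\}$ and is a product near $\partial\Sigma\times I$. They are \emph{stably isotopic} if they are isotopic rel boundary in $X\#k(S^2\times S^2)$ for some $k$, where the sums are taken away from both surfaces.
\end{definition}

\begin{definition}
A \emph{target} is a space $Q=\nu\cup_M K$, where $\nu$ is the disk bundle of a plane bundle over $\Sigma$, $M$ is its circle bundle, and $K$ is a connected aspherical CW complex containing $M$. A \emph{collapse} of $F$ is a map $c:X\to Q$ that takes a tubular neighborhood of $F$ to $\nu$ by a bundle isomorphism covering $F^{-1}$, and takes $E$ into $K$. It \emph{induces} a homomorphism $G\to\pi_1(K)$. A homotopy between collapses is unrestricted in the interior of $X$, but at all times it must restrict on $\partial X$ to a collapse of $F|_{\partial\Sigma}$.
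\end{definition}

Every homomorphism $G\to\Gamma$ is induced by a collapse: embed $E$ in a complex $K=K(\Gamma,1)$ and take the inclusion $X\to X\cup_EK$. Since $K$ is aspherical, this collapse is unique up to homotopy equivalences of targets that respect the decomposition. So a natural choice of $\Gamma$ gives an invariant of $F$. We use $G$ itself and the following group.

\begin{definition}\label{def:closure}
For a homomorphism $G\to\Gamma$, let $N_\Gamma$ be the normal closure of the image of $N$. The homomorphism is \emph{admissible} if $\Gamma$ is finitely presented, $G/N\to\Gamma/N_\Gamma$ and $H_1(N)\to H_1(N_\Gamma)$ are isomorphisms, and $H_2(N)\to H_2(N_\Gamma)$ is onto. The \emph{closure} $G\to\hG$ is the colimit of all admissible homomorphisms. A \emph{$\hG$-collapse} is a collapse that induces $G\to\hG$ for some identification $\pi_1(K)\cong\hG$. A \emph{$G$-collapse} is one that induces an isomorphism.
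\end{definition}

In \S\ref{sec:arf} we assign to a homotopy $h$ between such collapses a class $\Arf(h)\in H_1(\Sigma;\Z/2)$. Here is our main result.

\begin{theorem}\label{thm:main}
For any two surfaces $F_0,F_1:\Sigma\to X$, the following are equivalent.
\begin{enumerate}
\item $F_0$ and $F_1$ are concordant.
\item A $\hG_0$-collapse of $F_0$ and a $\hG_1$-collapse of $F_1$, into a common target, are joined by a homotopy $h$ with $\Arf(h)=0$.
\item Some collapse of $F_0$ that induces an admissible homomorphism is joined to a collapse of $F_1$ by a homotopy $h$ with $\Arf(h)=0$.
\end{enumerate}
If the components of $\Sigma$ are spheres or disks, then the condition $\Arf(h)=0$ is vacuous.
\end{theorem}

If we do not pass to the closure, the same invariant classifies a finer equivalence relation.

\begin{theorem}\label{thm:stable}
Two surfaces $F_0,F_1:\Sigma\to X$ are stably isotopic if and only if a $G_0$-collapse of $F_0$ and a $G_1$-collapse of $F_1$, into a common target, are joined by a homotopy $h$ with $\Arf(h)=0$. In that case they also become isotopic in $X$ after connected sum with unknotted tori.
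\end{theorem}

For spheres in a closed oriented 4-manifold we also determine which values the invariant takes after stabilization (Theorem \ref{thm:realize}).

When $X$ is closed and the targets have been identified, deciding whether two collapses are homotopic is a problem of obstruction theory in the groups $H^i(X;\pi_i(Q))$, $i=2,3,4$. In \S\ref{sec:examples} we work out several cases:
\begin{itemize}
\item For spheres with a dual, the obstruction in $H^3$ is the Freedman--Quinn invariant (Example \ref{ex:fq}).
\item In $S^2\times S^2$ there are exactly eight concordance classes of links of two nullhomologous spheres whose Seifert manifolds meet in a primitive class (Example \ref{ex:eight}).
\item The obstruction in $H^4$ separates infinitely many links of spheres that have the same group and the same Milnor invariants (Example \ref{ex:heisenberg}).
\item The Arf condition cannot be dropped for tori (Example \ref{ex:arf}).
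\end{itemize}

Klug and Miller \cite[Corollary 1.5]{KM21}, following Sunukjian \cite{Sun}, turn a concordance between surfaces with duals into a homeomorphism of pairs, provided that $\pi_1(X)$ is good. Our two theorems give a smooth counterpart for every fundamental group.

\begin{corollary}
Suppose that $N_0$ and $N_1$ are nilpotent. (They are trivial if $F_0$ and $F_1$ are connected and each has an immersed dual sphere.) Then $F_0$ and $F_1$ are concordant if and only if they are stably isotopic.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:closure}(3), $\hG_i=G_i$. So the condition in Theorem \ref{thm:main}(2) is the condition in Theorem \ref{thm:stable}.
\end{proof}

\section{Motivation and earlier work}\label{sec:motivation}

The results recalled in this section are not used in the proofs.

Kervaire \cite{Ker} showed that all 2-knots in $S^4$ are concordant. Sunukjian extended this as follows, and Hellsten \cite{Hel} has treated connected surfaces that are nonorientable or have boundary.

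\begin{theorem}[\cite{Sun}]
Homologous closed connected oriented surfaces of the same genus in a simply-connected 4-manifold have concordant images.
\end{theorem}

For general fundamental groups, the known classifications use a dual sphere.

\begin{theorem}[\cite{FQ,Stong,KM21}]
Let $S_0,S_1$ be homotopic 2-spheres in an oriented 4-manifold, and suppose that $S_0$ has a framed immersed dual. They are concordant if and only if $\fq(S_0,S_1)=0$.
\end{theorem}

If the dual is unframed, there is a secondary obstruction due to Stong \cite{Stong}; see \cite{KM22}. Klug and Miller end \cite{KM21} by asking what governs concordance when $\pi_1(\Sigma)\to\pi_1(X)$ is nontrivial, and Niu \cite{Niu} has found obstructions in that setting. In the absence of duals, Miller and Stees \cite{MS} used nilpotent quotients of $G$ to distinguish infinitely many links of spheres in $S^2\times S^2$. Theorem \ref{thm:main} applies in all of these situations. Sufficient conditions for stable isotopy can be found in \cite{AKMRS,GOP}, and stabilization by tubes is studied in \cite{BS,Mal}.

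The invariant comes from link theory. Cappell and Shaneson \cite{CS} related codimension two concordance in high dimensions to homology surgery, and Le Dimet \cite{LeD} described the homotopy theory involved for disk links. The group $\hG$ is a relative form of Levine's algebraic closure \cite{Lev}; a closure over the ambient fundamental group was used by Heck \cite{Heck}. Maps like our collapses were used in dimension three by Orr \cite{Orr} and Stees \cite{Stees}, where they are far from complete invariants. The closest predecessor of Theorem \ref{thm:main} is Cochran's homotopy-theoretic criterion for a link of 2-spheres in $S^4$ to be slice \cite{Coc}. Theorem \ref{thm:stable} is an analogue for isotopy classes of Kreck's stable classification of manifolds \cite{Kreck}.

The proof of Theorem \ref{thm:main} uses ambient Dehn surgery, as in \cite{Sun,KM21}. Without a dual sphere the required disks need not exist in $X\times I$. We create them by adding copies of $S^2\times S^3$ to $X\times I$, and then use the collapse map to show that these summands can be removed in the complement of the concordance.

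\section{The collapse invariant}\label{sec:invariant}

\subsection{The closure}

A map is \emph{2-connected} if it is bijective on $\pi_1$ and onto on $\pi_2$.

\begin{lemma}\label{lem:admissible}
A homomorphism from $G$ to a finitely presented group $\Gamma$ is admissible if and only if a collapse inducing it is 2-connected.
\end{lemma}

\begin{proof}
We may take $Q=X\cup_EK$. Then $\pi_1(Q)=\Gamma/N_\Gamma$, so we may assume that $G/N\cong\Gamma/N_\Gamma$. In that case $\Gamma$ is generated by $N_\Gamma$ and the image of $G$, so $H_1(N)\to H_1(N_\Gamma)$ is onto. Let $\widetilde E,\widetilde K$ be the covers with groups $N,N_\Gamma$. The Hurewicz theorem and excision give $\pi_2(Q,X)\cong H_2(\widetilde K,\widetilde E)$. Since $H_2(\widetilde E)\to H_2(N)$ is onto, the lemma follows from the exact sequence of the pair.
\end{proof}

\begin{lemma}\label{lem:closure}
\begin{enumerate}
\item $\hG$ is the colimit of a sequence $G\to\Gamma_1\to\Gamma_2\to\cdots$ in which every $G\to\Gamma_j$ is admissible.
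\item If $G\to\Gamma$ is admissible, then $\hG$ is also the closure of $\Gamma$ relative to $N_\Gamma$.
\item If $N$ is nilpotent, then $\hG=G$.
\end{enumerate}
\end{lemma}

\begin{proof}
The admissible groups, with homomorphisms under $G$, form an essentially countable category with initial object $G$. We show that it is filtered, which gives (1).

Let $\Gamma,\Gamma'$ be admissible, with targets $Q=X\cup_EK$ and $Q'=X\cup_EK'$. The inclusion $X\to Q\cup_XQ'$ is 2-connected. A target for the pushout of $\Gamma\leftarrow G\to\Gamma'$ is obtained by attaching cells of dimension at least three to $K\cup_EK'$. So the pushout is admissible.

Now let $\alpha,\beta:\Gamma'\to\Gamma$ be morphisms, and let $D\subset N_\Gamma$ be the normal closure of the elements $\alpha(x)\beta(x)^{-1}$. The group $\Gamma/D$ is finitely presented. Modulo $[N_\Gamma,D]$, conjugation by $\alpha(x)$ and by $\beta(x)$ agree on $N_\Gamma$. Hence $\alpha$ and $\beta$ agree modulo $[N_\Gamma,D]$ on all conjugates of the image of $N$. These elements and the image of $G$ generate $\Gamma'$, so $D=[N_\Gamma,D]$. The exact sequence
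\[H_2(N_\Gamma)\to H_2(N_\Gamma/D)\to D/[N_\Gamma,D]\to H_1(N_\Gamma)\to H_1(N_\Gamma/D)\to0\]
shows that $\Gamma/D$ is admissible. Thus the category is filtered.

For (2), a homomorphism $\Gamma\to\Gamma'$ is admissible exactly when $G\to\Gamma\to\Gamma'$ is, and the objects under $\Gamma$ are cofinal.

For (3), Stallings' theorem \cite{Sta} says that a homomorphism that is bijective on $H_1$ and onto on $H_2$ is bijective on all lower central quotients. So for admissible $\Gamma$ and large $k$, the quotient of $\Gamma$ by the $k$th lower central subgroup of $N_\Gamma$ is $G$. Every object therefore retracts onto $G$, and the colimit is $G$.
\end{proof}

By (1) and a mapping telescope, we may take the target of a $\hG$-collapse to be an increasing union of targets $Q_j$ for admissible groups. In particular a $\hG$-collapse is 2-connected.

\subsection{Transverse preimages}

Let $Z$ be a compact connected manifold, and let $h:Z\to Q$ be transverse to the zero section $\Sigma\subset\nu$. We always write
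\[Y=h^{-1}(\Sigma),\qquad r=h|_Y:Y\to\Sigma,\qquad W=\text{the exterior of }Y,\qquad\Gamma=\pi_1(K).\]
Since $Q\setminus\Sigma$ deformation retracts to $K$, a homotopy that does not change $Y$ makes $h$ a bundle map on a tubular neighborhood of $Y$, with $h(W)\subset K$. We do this without further comment.

\begin{lemma}\label{lem:spheres}
Suppose that $\pi_1(Z)\to\pi_1(Q)$ and $\pi_1(W)\to\Gamma$ are isomorphisms, and that $r$ is bijective on $\pi_0$ and onto on $\pi_1$. Then every element of the kernel of $\pi_2(Z)\to\pi_2(Q)$ comes from $\pi_2(W)$.
\end{lemma}

\begin{proof}
Use coefficients in $\Z[\pi_1(Z)]$, so that $H_2(Z)=\pi_2(Z)$. By the Thom isomorphism, $H_i(Z,W)\to H_i(Q,K)$ is the map $H_{i-2}(Y)\to H_{i-2}(\Sigma)$ for a local system on $\Sigma$. It is bijective for $i=2$ and onto for $i=3$. By the exact sequences of the two pairs, our element comes from a class in $H_2(W)$ that vanishes in $H_2(K)$. These are the homology groups of a connected cover of $W$ and of an aspherical space with the same fundamental group as that cover. By Hopf's theorem the class is spherical.
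\end{proof}

\subsection{The Arf invariant of a homotopy}\label{sec:arf}

Let $c:X\to Q$ be 2-connected. Call $c$ \emph{even} if $w_2(X)$ vanishes on the kernel of $\pi_2(X)\to\pi_2(Q)$, and \emph{odd} otherwise. Let $P$ be the Postnikov truncation of $BO$ that retains $\pi_1$ and $\pi_2$ in the even case, and only $\pi_1$ in the odd case. Maps to $P$ can be added and subtracted like stable bundles, and we use the same symbol for a bundle and its map to $P$. A \emph{structure} on a map to $P$ is a nullhomotopy. For a bundle, this is a spin structure in the even case and an orientation in the odd case.

Up to homotopy, $Q$ is obtained from $X$ by attaching cells of dimension at least three. Hence there is a map $\tau:Q\to P$ together with a structure on $TX-c^*\tau$, and this pair is unique up to homotopy. Indeed, the only possible obstruction is the value of $w_2$ on the attaching spheres of the 3-cells, and we chose $P$ to avoid it.

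Suppose that $c$ is a collapse of $F_0$ and that $h:X\times I\to Q$ is a homotopy from $c$ to a collapse of $F_1$. Make $h$ transverse rel boundary, so that $\partial Y=\partial(\Sigma\times I)$. The structure extends uniquely to one on $T(X\times I)-h^*\tau$. Along $F_0$ it identifies $\tau|_\Sigma$ with $T\Sigma+\nu$. As $Y$ has normal bundle $r^*\nu$, we obtain a structure on $TY-r^*T\Sigma$. We call a manifold with a map to $\Sigma$ and such a structure a \emph{$\Sigma$-manifold}.

\begin{lemma}
The structure on $\partial Y$ extends over $\Sigma\times I$, mapped to $\Sigma$ by the projection.
\end{lemma}

\begin{proof}
The obstructions lie in $H^j(\Sigma\times I,\partial;\Z/2)$ for $j=1$ and, in the even case, $j=2$. They are detected on $\gamma\times I$, where $\gamma\subset\Sigma$ is a point for $j=1$, and an embedded circle or proper arc for $j=2$. For a point we need the two points of $\partial(\gamma\times I)$ to bound an oriented 1-manifold. For a circle or arc we need the spin 1-manifold $\partial(\gamma\times I)$ to bound. In each case the transverse preimage $r^{-1}(\gamma)$ is such a nullbordism.
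\end{proof}

So $Y\cup_\partial(\Sigma\times I)$ defines a class in the bordism group $\Omega_3$ of closed 3-dimensional $\Sigma$-manifolds. We compute this group with the Atiyah--Hirzebruch spectral sequence. In the odd case it is zero. In the even case $\Omega_1^{\spin}=\Omega_2^{\spin}=\Z/2$ and $\Omega_3^{\spin}=0$, so
\[\Omega_3=H_1(\Sigma;\Omega_2^{\spin})\oplus H_2(\Sigma;\Omega_1^{\spin}).\]
Here the second summand is generated by the products of the closed components of $\Sigma$ with the nonbounding circle. Changing the extension over $\Sigma\times I$ adds an arbitrary element of this second summand.

\begin{definition}
In the even case, $\Arf(h)\in H_1(\Sigma;\Z/2)$ is the first coordinate of $[Y\cup_\partial(\Sigma\times I)]$. In the odd case, $\Arf(h)=0$.
\end{definition}

By transversality, $\Arf(h)$ depends only on the homotopy class of $h$ rel boundary. In both cases,
\begin{equation}\label{eq:arf}
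\Arf(h)=0\iff Y\text{ is bordant rel boundary to }\Sigma\times I\text{ as a $\Sigma$-manifold}.
\end{equation}

\section{Concordance of surfaces}\label{sec:concordance}

In the moves and lemmas of this section, $\Gamma$ is finitely presented and $h:Z^n\to Q$ is 2-connected. We need $n=5$ for Theorem \ref{thm:main} and $n=4$ for Theorem \ref{thm:realize}. All homotopies of $h$ are rel $\partial Z$. To \emph{stabilize} $h$ is to compose it with the pinch map $Z\#k(S^2\times S^{n-2})\to Z$, with the sums taken away from $Y$. The new summands are spin, so this preserves 2-connectivity, the parity, and the $\Sigma$-manifold $Y$.

We have two ways to change $Y$ by a homotopy of $h$.

\begin{move}[Add a trivial sphere]\label{move:birth}
Let $y\in\Gamma$ be a conjugate of a fiber of $M$. Choose a map $e:D^2\cup[1,2]\to Q$ that is a fiber of $\nu$ on $D^2$ and a path in $K$ to the basepoint on $[1,2]$, so that $\partial D^2\cup[1,2]$ represents $y$. Make $h$ constant on a small ball $B\subset W$ at the basepoint. Redefine it there as the composite of $e$ with a map $(B,\partial B)\to(D^2\cup[1,2],2)$ for which the preimage of $0$ is a transversely cut out unknotted $(n-2)$-sphere. Since $D^2\cup[1,2]$ is contractible, $h$ changes by a homotopy. This adds a sphere to $Y$ and adds $y$ to the image of $\pi_1(W)$.
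\end{move}

\begin{move}[Ambient surgery]\label{move:surgery}
Let $k\in\{1,2\}$, and let $\Delta\subset Z$ be an embedded $k$-disk that meets $Y$ in $\partial\Delta$ and is radial near $Y$. Assume that $h|_{\Delta\cap W}$ is homotopic in $K$, rel boundary, into $M$. If $k=2$, assume also that $\Delta$ is the core of an $(n-1)$-dimensional handle attached to $Y$. We homotope $h$ so that $Y$ is surgered along this handle, or along a suitable handle with core $\Delta$ if $k=1$.

After a homotopy that does not change $Y$, a neighborhood $U$ of $\Delta$ maps into the interior of $\nu$, which we regard as a vector bundle. Choose coordinates $(x,y,t)\in\R^k\times\R^{n-1-k}\times\R$ on $U$ in which the handle lies in $\{t=0\}$ and $Y$ is the zero set of
\[s_0=|x|^2-|y|^2-1+it.\]
Trivialize the pullback of $\nu$ to $U$, so that the fiber coordinate of $h$ becomes a function $s:U\to\C$. We may assume that $s$ and $s_0$ give $Y\cap U$ the same normal orientation. For $k=2$ this holds because $Y\cap U$ is connected, and for $k=1$ it dictates the choice of handle. Deform $s$ near $Y$ so that it is a complex multiple of $s_0$ on each small normal disk. Then $s=as_0$ for a function $a:U\to\C^*$. Replace $s$ by $a(s_0+\rho)$, where $\rho$ is a compactly supported real function for which $\{s_0+\rho=0\}$ is the surgered manifold. The linear homotopy gives the required homotopy of $h$.

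Outside a neighborhood of the handle, the old and new exteriors agree. This common part is the old exterior with the core removed, and the new exterior with the cocore removed. So if $\pi_1(W)\to\Gamma$ is onto, it remains onto. If $n=5$ and $k=2$, then core and cocore have codimension three, and $\pi_1(W)\to\Gamma$ is unchanged.
\end{move}

\begin{lemma}\label{lem:prepare}
After a stabilization and a homotopy of $h$, the map $r$ is bijective on $\pi_0$ and $\pi_1(W)\to\Gamma$ is an isomorphism. If $r$ was already bijective on $\pi_0$ and $\pi_1(W)\to\Gamma$ was onto, this can be done without changing the abstract pair $(Y,r)$.
\end{lemma}

\begin{proof}
The group $\pi_1(W)$ maps onto $\pi_1(Z)=\pi_1(Q)$. So $\Gamma$ is generated by its image and finitely many conjugates of fibers of $M$. By Move \ref{move:birth} we make $\pi_1(W)\to\Gamma$ and $\pi_0(Y)\to\pi_0(\Sigma)$ onto. Two components of $Y$ over the same component of $\Sigma$ can now be joined by an arc whose image in $K$ is homotopic into $M$. By Move \ref{move:surgery} we make $r$ bijective on $\pi_0$.

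As $\Gamma$ is finitely presented, the kernel of $\pi_1(W)\to\Gamma$ is normally generated by disjoint circles $\gamma_1,\dots,\gamma_k\subset W$. Attach 2-handles to $Z\times I$ along the $\gamma_j\times\{1\}$, with framings to be chosen, and extend $h$ by mapping the handles into $K$. Each $\gamma_j$ is nullhomotopic in $Z$, because $\pi_1(Z)=\pi_1(Q)$. A nullhomotopy and the core of the handle form a 2-sphere $R_j$. Since $\pi_2(Z)\to\pi_2(Q)$ is onto, we can choose the nullhomotopy so that $R_j$ maps trivially to $\pi_2(Q)$.

By general position, these nullhomotopies may be taken to form an isotopy from the $\gamma_j$ to small unknotted circles. Give those circles the trivial framing. The trace of the surgeries is then $(Z\times I)\natural k(S^2\times D^{n-1})$, and its new 2-spheres represent the $R_j$. Hence the map on its upper boundary $Z\#k(S^2\times S^{n-2})$ is homotopic to the stabilization of $h$. The preimage of $\Sigma$ under this map is $Y$, and the new exterior is $W$ surgered along the $\gamma_j$, which has group $\Gamma$.
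\end{proof}

In the next lemma $TZ-h^*\tau$ has a structure, and $Y$ is the resulting $\Sigma$-manifold. The lemma plays the role of the framing arguments in \cite{Sun} and \cite[\S5]{KM21}.

\begin{lemma}\label{lem:framing}
Assume the hypotheses of Lemma \ref{lem:spheres}. Let $\ell\subset Y$ be a circle with a normal framing $\phi$ in $Y$, such that the trace of surgery on $(\ell,\phi)$ is a bordism of $\Sigma$-manifolds. Then $\ell$ bounds a generically immersed disk $\Delta\subset Z$, with interior disjoint from $Y$, such that $h|_{\Delta\cap W}$ is homotopic rel boundary into $M$ and $\phi$ extends to independent normal vector fields on $\Delta$.
\end{lemma}

\begin{proof}
The core of the trace gives a nullhomotopy $d:D^2\to\Sigma$ of $r|_\ell$. Trivialize $d^*T\Sigma$, and choose a frame $(e_1,e_2)$ of $d^*\nu$. Then $e_1$ lifts $d$ to a disk in $M$, whose boundary is the image of the pushoff of $\ell$ along $e_1$. Since $\pi_1(W)=\Gamma$, this pushoff bounds a disk in $W$, which we extend radially to $\Delta$. Since $K$ is aspherical, $h|_{\Delta\cap W}$ is homotopic rel boundary to the lift of $d$. In particular $h|_\Delta\simeq d$ rel boundary in $Q$.

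The fields $(\phi,e_2)$ frame the normal bundle of $\Delta$ along $\ell$. Consider the obstruction in $\pi_1(SO)=\Z/2$ to extending this framing stably over $\Delta$.

In the even case, our trivializations turn the structure on $Y$ into a spin structure on $TY|_\ell$, and hence on $TZ|_\ell$. It extends over $TZ|_\Delta$, because $h|_\Delta\simeq d$ and the structure is defined on all of $Z$. By hypothesis it also extends over the abstract 2-handle attached with framing $\phi$. So $TZ|_\Delta$ and the bundle $T\Delta\oplus\R^{n-2}$, identified along $\ell$ by $(\phi,e_2)$, induce the same spin structure there. Thus the obstruction vanishes.

In the odd case, Lemma \ref{lem:spheres} gives a 2-sphere in $W$ on which $w_2$ is nonzero. Tubing $\Delta$ to this sphere changes the obstruction, so again we may assume that it vanishes.

For $n=5$ the normal bundle has rank three, and we are done. For $n=4$ the relative Euler number is even, and we make it zero by adding local double points to $\Delta$.
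\end{proof}

The last ingredient will let us undo the stabilizations.

\begin{lemma}\label{lem:isotope}
Let $C$ be a compact 3-dimensional submanifold of a 5-manifold $Z$, and let $R$ be a closed surface embedded in the interior of $Z$. If $R$ is homotopic into $Z\setminus C$, then it is isotopic into $Z\setminus C$.
\end{lemma}

\begin{proof}
A generic map of a surface to a 5-manifold is an embedding. A generic homotopy is an isotopy except for finitely many crossing changes, each of which pushes a small disk along an arc and through another sheet. So it suffices to show that if $R'$ is isotopic into $Z\setminus C$, then so is the result $R''$ of a crossing change along an arc $a$. Carry $R'$ off $C$ by an ambient isotopy. As $1+3<5$, a further small isotopy carries $a$ off $C$. Up to isotopy $R''$ lies in any neighborhood of $R'\cup a$, so it too is isotopic into $Z\setminus C$.
\end{proof}

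\begin{proposition}\label{prop:surgery}
Let $h$ be a homotopy from a collapse of $F_0$ to a collapse of $F_1$. Suppose that $G_0\to\Gamma$ is admissible and $\Arf(h)=0$. Then there is a concordance from $F_0$ to $F_1$ whose exterior has fundamental group $\Gamma$, with the inclusions of the ends inducing the given maps $G_i\to\Gamma$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:prepare}. Now $h$ is defined on $Z=(X\times I)\#k(S^2\times S^3)$, and it is nullhomotopic on the spheres $R_j=S^2\times\{pt\}$ in the summands. The map $r$ has the section $F_0$, so the hypotheses of Lemma \ref{lem:spheres} hold. By \eqref{eq:arf}, there is a bordism $V$ of $\Sigma$-manifolds, rel boundary, from $Y$ to $\Sigma\times I$.

We first arrange that $V$ has only 2-handles. Discard its closed components. Over each component of $\Sigma$, the bordism and both of its ends are connected, so we may eliminate the 0- and 4-handles. Since $r$ is onto on $\pi_1$, the core of each 1-handle can be closed up in a collar of $Y$ to a circle that is nullhomotopic in $\Sigma$. This circle preserves orientation. Surger it, using a framing for which the result is again a $\Sigma$-manifold. This replaces a boundary summand $S^1\times D^3$ by $S^2\times D^2$, and so trades the 1-handle for a 2-handle. The same argument from the other end removes the 3-handles.

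Thus $\Sigma\times I$ is obtained by surgery on a framed link in $Y$, each component of which satisfies the hypothesis of Lemma \ref{lem:framing}. In dimension five the disks given by that lemma are embedded and disjoint, and the extended framings thicken them to 4-dimensional 2-handles. Move \ref{move:surgery} along these handles changes $Y$ into a copy $C$ of $\Sigma\times I$ in $Z$, whose exterior $W$ still has group $\Gamma$.

We have changed $h$ only by a homotopy, so it is still nullhomotopic on each $R_j$. By Lemma \ref{lem:spheres} the $R_j$ are homotopic into $W$, and by Lemma \ref{lem:isotope} their union is isotopic into $W$. Surger $Z$ along the isotoped spheres. The result is diffeomorphic to $X\times I$ rel boundary, and it contains $C$. Surgery on 2-spheres in a 5-manifold does not change the fundamental group, so the exterior of $C$ has group $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
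Proposition \ref{prop:surgery} shows that (3) implies (1).

Conversely, let $C$ be a concordance with exterior $W$. Attach cells of dimension at least three to $W$ to obtain an aspherical complex $K$. Identify the tubular neighborhood of $C$ with $\nu\times I$, where $\nu$ is that of $F_0$. Then $(X\times I)\cup_WK$ deformation retracts to the target $Q=(\nu\times\{0\})\cup K$, by a retraction that projects $\nu\times I$ to $\nu\times\{0\}$ after a homotopy, and takes $W$ into $K$. The resulting map $h:X\times I\to Q$ is 2-connected. It is a homotopy between collapses of $F_0$ and $F_1$, with $Y=C$ and $r$ the projection. So $\Arf(h)=0$, and (3) holds by Lemma \ref{lem:admissible}.

Assume (3). The two collapses are homotopic, so both are 2-connected and both maps $G_i\to\Gamma$ are admissible. In both cases $N_\Gamma$ is the kernel of $\Gamma\to\pi_1(Q)$. Lemma \ref{lem:closure}(2) gives $\hG_0=\widehat\Gamma=\hG_1$. Enlarge $K$ to a $K(\widehat\Gamma,1)$. If the map to the enlarged target is even, then so was the original one, and $\Arf(h)$ is unchanged. If it is odd, there is nothing to check. This proves (2).

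Finally, assume (2), and write the target as an increasing union of targets $Q_j$ for admissible groups. By compactness $h$ has image in some $Q_j$, and for large $j$ the map $X\to Q_j$ has the same parity as the map to the union. Then (3) holds with target $Q_j$.
\end{proof}

One dimension lower, the same argument constructs surfaces with a prescribed invariant. We need one more move, a form of Norman's trick \cite{Nor}.

\begin{move}[Remove a double point]\label{move:norman}
Let two sheets of framed surfaces in a 4-manifold cross transversely at $p$. They meet the boundary of a small ball about $p$ in a Hopf link. The two factors of $S^2\times S^2$ do the same at their common point. Take the connected sum along these two balls, matching the links, and cap off the sheets with the punctured factors. This removes the double point, keeps the surfaces framed, and changes nothing outside the ball.
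\end{move}

Let $X$ be closed and oriented, and let $\Sigma$ be a union of 2-spheres $\Sigma_j$. Let $c:X\to Q$ be 2-connected, and suppose that each transverse preimage $Y_j=c^{-1}(\Sigma_j)$ maps to $\Sigma_j$ with degree $\pm1$. Pulling back to $Y_j$ shows that $\tau$ and $T\Sigma+\nu$ have the same $w_2$ on $\Sigma_j$. So they can be identified there, uniquely once orientations are fixed. Thus $Y_j$ is a $\Sigma$-manifold; in the even case this means that it is a spin surface. If $c$ is homotopic to a collapse, the degree condition holds and these spin surfaces have Arf invariant zero. There are no further stable constraints.

\begin{theorem}\label{thm:realize}
Let $c:X\to Q$ be as in the previous paragraph, with $\pi_1(K)$ finitely presented. If $c$ is even, assume that each $Y_j$ has Arf invariant zero. Then some stabilization $X\#k(S^2\times S^2)\to Q$ of $c$ is homotopic to a $G$-collapse of a link of 2-spheres.
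\end{theorem}

\begin{proof}
Apply Lemma \ref{lem:prepare}; the degrees and Arf invariants are bordism invariants and do not change. If some $Y_j$ has positive genus, choose a nonseparating circle $\ell\subset Y_j$. In the even case choose it to have the bounding spin structure, which is possible because the Arf invariant is zero. Lemma \ref{lem:framing} gives a framed immersed disk with boundary $\ell$. Make it embedded by Move \ref{move:norman}, which stabilizes $c$. As $K$ is aspherical, Move \ref{move:surgery} still applies to this disk. It lowers the genus and keeps $\pi_1(W)\to\Gamma$ onto. Apply Lemma \ref{lem:prepare} again, without changing $Y$, and repeat. In the end each $Y_j$ is a sphere and $\pi_1(W)=\Gamma$. A final homotopy makes $r$ a diffeomorphism.
\end{proof}

\section{Stable isotopy}\label{sec:stable}

Call a concordance with exterior $W$ a \emph{$\pi_1$-concordance} if both maps $G_i\to\pi_1(W)$ are isomorphisms. We will show that such a concordance exists exactly when the surfaces are stably isotopic.

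A \emph{system} for a surface $F'\subset X$ is a collection $A$ of disjoint 3-dimensional 2-handles attached to $F'$, which we name by their cores $A_i$. Write $F'_A$ for the surgered surface. Systems $A$ and $B$ are \emph{dual} if $\partial A_i$ and $\partial B_j$ meet transversely in $\delta_{ij}$ points and the cores are otherwise disjoint.

\begin{lemma}\label{lem:dual}
If $A$ and $B$ are dual, then $F'_A$ is isotopic to $F'_B$. The isotopy induces the diffeomorphism obtained by cancelling the handles abstractly, whose isotopy class depends only on the boundary curves.
\end{lemma}

\begin{proof}
The handles $A_i\times I$ and $B_i\times I$ meet in a square, so their union is a 3-ball. Its boundary is the union of a disk in $F'_A$ and a disk in $F'_B$. These balls are disjoint, and the two surfaces agree outside them. Push across the balls.
\end{proof}

An arc with ends on a surface is \emph{trivial} if its part in the exterior is homotopic rel ends into the normal circle bundle. Homotopic arcs in a 4-manifold are isotopic. So disjoint trivial arcs can be isotoped simultaneously to short standard arcs, by sliding one end of each along the surface. There are two tubes with a given core. For a short arc, the one that creates an orientation-preserving loop adds an unknotted torus \cite{Boyle}.

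\begin{lemma}\label{lem:morse}
After an isotopy rel boundary, a $\pi_1$-concordance $C$ consists of a middle level $F'$, a system $A$ attached below it, a system $B$ attached above it, and the traces of isotopies from $F'_A$ to $F_0$ and from $F'_B$ to $F_1$. Moreover:
\begin{enumerate}
\item $\partial A_i$ and $\partial B_j$ meet transversely in $\delta_{ij}$ points;
\item $F'$ is isotopic to the connected sum of either $F_i$ with unknotted tori, and each of $A$ and $B$ has a dual system.
\end{enumerate}
\end{lemma}

\begin{proof}
In codimension two, an isotopy puts the critical points of the height function on $C$ in order of index \cite{BP}. So $C$ begins with the births of unknotted spheres bounding disjoint balls in $X\setminus F_0$. Then disjoint tubes are attached, giving a surface $F'$. Read from the top, the rest of $C$ has the same form. A critical point of index $k$ adds a $(k+1)$-handle to the exterior. Thus $W$ is built from the exterior $E'$ of $F'$ by handles of index at least three on both sides, and $\pi_1(E')=\pi_1(W)$. Similarly $\pi_0(F')=\pi_0(C)$.

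We remove the births. Let $U$ be one of the newborn spheres. Join it by an arc $a$, whose interior misses the balls and solid tubes, to the component of $F_0$ that lies in the same component of $C$. Since $G_0\to\pi_1(E')$ is onto, we can alter $a$ by a loop that misses the balls and solid tubes so that it becomes trivial for $F'$. A suitable tube along $a$ then adds an unknotted torus to $F'$. So an isotopy of $C$ creates a cancelling pair of critical points at the middle level, of index one and two, the first of which is this tube. Attach the new tube before all the others. It misses the interior of the ball bounded by $U$, so it cancels the birth of $U$. No deaths have been created. In this way we remove all births, and by symmetry all deaths.

Now $(F',\partial A,\partial B)$ is a Heegaard diagram of the product $C$. By the Reidemeister--Singer theorem, it can be made to satisfy (1) by isotopies of the curves, handle slides, and the creation of cancelling pairs. These are realized by isotopies of $C$: we slide the feet of the tubes, and we create pairs in small balls.

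For (2), view $F'$ as $F_0$ with tubes attached, whose cocores are the $A_i$. The core of a tube, pushed down into $E_0$, is homotopic in $W$ to a path in the normal circle bundle of $C$. That bundle is the product of the circle bundle of $F_0$ with $I$. So the path is homotopic within it to a path $b$ in the circle bundle of $F_0$. As $G_0\to\pi_1(W)$ is injective, the core is homotopic to $b$ in $E_0$, and hence is trivial. Shorten it by sliding a foot along $b$. The resulting loop over the tube is nullhomotopic in $C$, so it preserves orientation. Hence the tubes add unknotted tori, and the disks bounded by their longitudes form a system dual to $A$. The same argument applies to $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
By Proposition \ref{prop:surgery} and the proof that (1) implies (3) in Theorem \ref{thm:main}, the stated condition holds exactly when there is a $\pi_1$-concordance.

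Suppose that there is one, and put it in the form of Lemma \ref{lem:morse}. Part (2) of that lemma gives the last sentence of the theorem. Let $L$ be dual to $A$, and let $L'$ be dual to $B$. We may assume that the interiors of $A$ and $B$ meet transversely in finitely many points $p_1,\dots,p_k$, none of which lies on $F_0$ or $F_1$. These points also miss $F'$, $L$ and $L'$. By Lemma \ref{lem:dual}, there are isotopies in $X$ from $F_0$ to $F'_L$ and from $F'_{L'}$ to $F_1$. They are 3-dimensional, so we may assume that they miss small balls about the $p_j$.

Perform Move \ref{move:norman} in these balls. In $X\#k(S^2\times S^2)$, the systems $A$ and $B$ become systems $A^*$ and $B^*$ with the same boundary curves. Consecutive members of the list
\[L,\quad A^*,\quad B^*,\quad L'\]
are dual. By Lemma \ref{lem:dual}, $F'_L$ is isotopic to $F'_{L'}$ in the stabilized manifold. So the images of $F_0$ and $F_1$ are stably isotopic.

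It remains to compare parametrizations. The diffeomorphisms induced by passing from $A$ to $L$ and from $L$ to $A^*$ cancel, and similarly for $B$. So the diffeomorphism $F_0(\Sigma)\to F_1(\Sigma)$ induced by our isotopy comes from a product structure on $C$. It is therefore homotopic to $F_1F_0^{-1}$ rel boundary, and homotopic diffeomorphisms of a surface are isotopic.

Conversely, suppose that $F_0$ and $F_1$ are isotopic in $X_k=X\#k(S^2\times S^2)$. The cobordism $(X\times I)\natural k(S^2\times D^3)$ from $X$ to $X_k$ contains $F_i\times I$. Glue one copy to each end of $X_k\times I$, which contains the trace of the isotopy. We obtain a copy of $\Sigma\times I$ in $(X\times I)\#k(S^2\times S^3)$ whose exterior has the same group as either end. It misses the spheres $S^2\times\{0\}$ in the first copy. Surgery on these spheres gives a $\pi_1$-concordance in $X\times I$.
\end{proof}

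\section{Links in simply-connected 4-manifolds}\label{sec:links}

In this section $X$ is closed, simply-connected and spin, and $L$ is a link of $m$ nullhomologous 2-spheres. No component has a dual, even algebraically. We have $N=G$, the oriented meridians are a basis of $H_1(G)$, and $H_2(E)=H_2(X)$. Surgery on $L$ gives a closed spin 4-manifold $M_L$ with fundamental group $G$. So we obtain
\[\mu_L:H_2(X)\to H_2(\hG)\qquad\text{and}\qquad\theta_L=[M_L]\in\Omega_4^{\spin}(B\hG).\]
The map $\mu_L$ is onto. By Stallings' theorem $\hG$ determines the nilpotent quotients of $G$, so the group $\hG$, its meridians and $\mu_L$ together contain the Milnor invariants of $L$.

\begin{theorem}\label{thm:links}
Let $L_0,L_1$ be two such links, with $H_2(\hG_0)$ torsion-free. They are concordant if and only if there is an isomorphism $\hG_0\to\hG_1$ that preserves the conjugacy class of each oriented meridian and carries $(\mu_{L_0},\theta_{L_0})$ to $(\mu_{L_1},\theta_{L_1})$.
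\end{theorem}

\begin{proof}
The group of the exterior $W$ of a concordance is admissible for both links, and this identifies their closures. We have $H_2(W)=H_2(X)$, and surgery on the concordance is a spin bordism from $M_{L_0}$ to $M_{L_1}$. This proves necessity.

For the converse, identify both closures with one group $\Gamma$. Choose $K=K(\Gamma,1)$ to contain $m$ copies of $D^3\times S^1$ representing the meridians. Attach copies of $S^2\times D^2$ along their boundaries to form a target $Q$. Each $L_i$ has a $\hG_i$-collapse $c_i:X\to Q$ that preserves the orientations of the normal disks. The space $Q$ is simply-connected, $H_2(Q)=H_2(\Gamma)$, and $c_i$ induces $\mu_{L_i}$. So $c_0$ and $c_1$ are homotopic on the 2-skeleton of $X$, and $c_1$ is obtained from $c_0$ by adding some $\delta\in\pi_4(Q)$ on the top cell.

\emph{The class $\delta$ is stably trivial.} Form $K^+$ from $Q$ by filling each 4-sphere $\partial(D^3\times D^2)$ with $D^3\times D^2$. The trace of surgery on $L_i$ maps to $K^+$, so $[X,c_i]$ and $\theta_{L_i}$ have the same image in $\Omega_4^{\spin}(K^+)$. Hence $[X,c_1]-[X,c_0]\in\Omega_4^{\spin}(Q)$ is a linear combination of the filled 4-spheres. Its coefficients vanish, since both maps have degree one over each $S^2\times D^2$. Thus $[S^4,\delta]=0$. As $Q$ is simply-connected, its reduced spin bordism group in degree four is $\pi_4^s(Q)$.

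\emph{The class $\delta$ lies in the subgroup generated by the Whitehead products $[\pi_2(Q),\pi_3(Q)]$.} As $H_2(Q)$ is finitely generated and free, we may take the 3-skeleton $Q^3$ to be a wedge of 2-spheres $x_i$ and 3-spheres $y_j$. The Hurewicz image of $\delta$ is zero, so $\delta$ comes from $\pi_4(Q^3)$. By the Blakers--Massey theorem, $\pi_5(Q,Q^3)\to\pi_5^s(Q,Q^3)$ is onto. So $\delta$ comes from a stably trivial element of $\pi_4(Q^3)$. By Hilton's theorem, such an element is a combination of the classes $[x_i,y_j]$, $[x_i,[x_j,x_k]]$ and $[x_i,x_j]\eta$. The identity
\[[x_i\eta,x_j]=[x_i,x_j]\eta\pm[[x_i,x_j],x_i]\]
of Barcus and Barratt \cite{BB} now proves the claim.

Finally, let $u_i$ be a basis of $\pi_2(X)$, and let $(q_{ij})$ be the matrix of the cup product form in the dual basis. The form is even, so the top cell of $X$ is attached by $\sum_{i<j}q_{ij}[u_i,u_j]+\sum_i\frac12q_{ii}[u_i,u_i]$. By \cite{BB}, changing the homotopy on $u_i$ by $\beta\in\pi_3(Q)$ changes $\delta$ by $\pm\sum_jq_{ij}[c_{0*}u_j,\beta]$. The matrix is unimodular and $c_{0*}$ is onto $\pi_2(Q)$, so we can change $\delta$ to zero. Thus $c_0\simeq c_1$, and Theorem \ref{thm:main} applies.
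\end{proof}

The $i$th component of $L$ bounds an oriented 3-manifold $V_i$ that misses the other components. Take the $V_i$ to be transverse. Their intersections are normally framed in $X$, and so are closed spin manifolds.

\begin{corollary}\label{cor:abelian}
Consider the links for which the classes $[V_i\cap V_j]$, $i<j$, are a basis of a direct summand of $H_2(X)$. For these links, a complete set of concordance invariants is
\[[V_i\cap V_j]\in H_2(X),\qquad\Arf(V_i\cap V_j)\in\Z/2,\qquad[V_i\cap V_j\cap V_k]\in\Omega_1^{\spin}=\Z/2.\]
\end{corollary}

\begin{proof}
The classes $[V_i\cap V_j]$ are dual to the coordinates of $H_2(X)\to H_2(\Z^m)$, so this map is onto. Hence the abelianization $G\to\Z^m$ is admissible, and $\hG=\Z^m$ by Lemma \ref{lem:closure}. The torus splits stably as a wedge of spheres. So $\theta_L$ is determined by the signature of $X$ and the spin bordism classes of the double, triple and quadruple intersections. The last of these are the numbers $[V_i\cap V_j]\cdot[V_k\cap V_l]$. Now apply Theorem \ref{thm:links}.
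\end{proof}

\section{Examples}\label{sec:examples}

The first example locates the Freedman--Quinn invariant within the collapse. The other three exhibit parts of the classification that neither $\fq$ nor the Milnor invariants detect.

\begin{example}\label{ex:fq}
Let $X$ be closed and oriented, with group $\pi$, and let $T_X$ be the set of elements of order two in $\pi$. Let $S_0$ be a sphere with an immersed dual. Then $\hG_0=G_0=\pi$, and $Q\simeq B\pi\vee(\nu/M)$. The universal cover of $Q$ is a wedge of copies of $\nu/M$, with bottom cells $\iota_g$ for $g\in\pi$. So $\pi_2(Q)=\Z\pi$, and the first obstruction group $H^2(X;\Z\pi)=\pi_2(X)$ records the homotopy class of the sphere. Next,
\[\pi_3(Q)=\big(\Z\pi\otimes\pi_3(\nu/M)\big)\oplus\bigoplus_{\{g,g'\}}\Z\,[\iota_g,\iota_{g'}],\]
where the sum is over unordered pairs of distinct elements. The only orbits of pairs with nontrivial stabilizer are those of $\{1,t\}$ for $t\in T_X$. By Poincar\'e duality and Shapiro's lemma,
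\[H^3(X;\pi_3(Q))\cong H_1(\pi;\pi_3(Q))\cong\F_2T_X.\]

Now take a generically immersed based concordance from $S_0$ to $S_1$, with lifts $Y_g\subset\widetilde X\times I$. Collapsing it defines a map to $Q$ on the complement of a neighborhood of its double circles. A 3-sphere linking a circle of $Y_g\cap Y_{g'}$ meets the two sheets in a Hopf link, so it maps by $\pm[\iota_g,\iota_{g'}]$. The obstruction cocycle is therefore dual to the double locus with these coefficients. Its $t$-coordinate is the class of $(Y_1\cap Y_t)/t$ in $H_1(\widetilde X/t)=\Z/2$, which counts the circles of $Y_1\cap Y_t$ preserved by $t$. This is the formula for $\fq$ in \cite[Proposition 4.8]{KM21}.
\end{example}

\begin{example}\label{ex:eight}
Take $X=S^2\times S^2$ and $m=2$ in Corollary \ref{cor:abelian}. The class $[V_1\cap V_2]$ is primitive and has square zero, which leaves four possibilities. With the Arf invariant this gives at most eight concordance classes. We show that all eight occur.

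Let $\kappa$ be the unknot or the trefoil, and let $Y_\kappa$ be its 0-surgery. Surger $S^1\times Y_\kappa$ along $S^1\times\{pt\}$ with the product framing. Then surger a meridian of $\kappa$, with a framing that gives a spin manifold. The result bounds $Y_\kappa^\circ\times D^2$ with a 2-handle attached along the meridian, where $Y_\kappa^\circ$ is $Y_\kappa$ minus a ball. For the trefoil, this 5-dimensional handlebody has presentation $\langle a,b\mid aba=bab,\lambda,a\rangle$, with $\lambda$ the longitude. Both 1-handles cancel, so the handlebody is $S^2\times D^3$. The unknot gives the same answer.

The belt spheres of the two surgeries thus form a link $L\subset S^2\times S^2$ with $M_L=S^1\times Y_\kappa$. Here $V_1\cap V_2$ is a capped-off Seifert surface for $\kappa$. Its class is primitive, and its Arf invariant is that of $\kappa$. Orientation-preserving diffeomorphisms of $S^2\times S^2$ permute the four possible classes transitively, so we obtain all eight.
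\end{example}

\begin{example}\label{ex:heisenberg}
We construct infinitely many pairwise nonconcordant links in one connected sum of copies of $S^2\times S^2$, all with the same group, the same meridians, and the same map $\mu_L$.

Let $K$ be the circle bundle over $T^4$ with Euler class $e_1e_2+e_3e_4$. Its group $\Gamma$ is nilpotent, with generators $x_1,\dots,x_4$. By the Gysin sequence, $H_1(K)=\Z^4$, $H_2(K)=\Z^5$ and $H_4(K)=\Z^4$, and all products of classes in $H^2(K)$ vanish. The preimage of the torus spanned by the first three coordinates is the product $O$ of a 3-dimensional nilmanifold and a circle. It represents a primitive class $\alpha\in H_4(K)$. Its group has generators $y_1,y_2,y_3$, with $y_3$ the circle factor.

Put a four-component unlink in a ball in $O$, and call its meridians $x_1,\dots,x_4$. For $n\ge1$, surger circles in its complement that represent a fixed finite set of relators for $\Gamma$ and the elements
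\[y_1x_1^{-1},\qquad y_2x_2^{-1},\qquad y_3x_3^{-n}.\]
Use the framings determined by a fixed spin structure on $O$. We obtain a link $L_n$ with group $\Gamma$ in a simply-connected spin 4-manifold of signature zero. Its components are nullhomologous, because the meridians are a basis of $H_1(\Gamma)$. The homotopy classes of the circles in $O$ do not depend on $n$, so neither does the ambient manifold. By Wall \cite{Wall}, after a fixed number of stabilizations it is $X=\#k(S^2\times S^2)$.

The image of $\theta_{L_n}$ in $H_4(K)$ is represented by the map $O\to K$ that wraps the circle factor $n$ times, so it is $n\alpha$. As $\widehat\Gamma=\Gamma$ and automorphisms preserve divisibility, the $L_n$ are pairwise nonconcordant.

The dual of $\mu_{L_n}$ embeds $H^2(K)$ in $H^2(X)$ as an isotropic direct summand. Such a summand extends to a hyperbolic one with hyperbolic complement, so any two of these embeddings differ by an isometry. Every isometry of the form of $X$ is induced by a diffeomorphism \cite{Wall}. After moving the $L_n$ by diffeomorphisms, all of the maps $\mu_{L_n}$ are therefore equal.
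\end{example}

\begin{example}\label{ex:arf}
Let $X=S^1\times S^1\times D^2$, and let $F_0$ be the zero section. Let $F_1=S^1\times J$, where $J$ is the core of the solid torus with a trefoil tied in a small ball. Here $\hG_0=G_0=\Z^3$, and the identity of $X$ is an even $\hG_0$-collapse of $F_0$.

Any oriented cobordism $Y\subset X\times I$ from $F_0$ to $F_1$ is the transverse zero set of a map $g:X\times I\to D^2$ that extends the projection on $X\times\{0\}\cup\partial X\times I$. Since $H^1(E_1,\partial X)=0$, we may use the same $g$ on $X\times\{1\}$ for every $Y$. Pair $g$ with the projection to $S^1\times S^1$, and follow this with a fixed adjustment at the top end. This gives a homotopy $h_Y$ from the identity to a collapse of $F_1$. As $D^2$ is convex, the homotopy class of $h_Y$ rel boundary does not depend on $Y$.

If $Y$ were a concordance, then after reparametrizing it by a loop of translations, $r$ would be homotopic rel boundary to the projection. This would give $\Arf(h_Y)=0$. But we can take $Y=S^1\times V$, where $V$ is the genus one cobordism given by a Seifert surface of the trefoil. The trefoil has Arf invariant one, so $\Arf(h_Y)=[S^1\times\{pt\}]\ne0$. Thus $F_0$ and $F_1$ have homotopic collapses but are not concordant.
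\end{example}

\section{Further questions}\label{sec:questions}

Theorem \ref{thm:main} holds in $X$ itself, but Theorem \ref{thm:realize} adds copies of $S^2\times S^2$. Realization in $X$ includes the minimal genus problem, so one should expect a simple answer only in a relative form.

\begin{question}
Let $X$ be closed, and let $c$ be a $\hG$-collapse of a link of spheres in $X$. Which maps that agree with $c$ on the 2-skeleton are homotopic to collapses of links in $X$?
\end{question}

In our examples the closure is nilpotent. In general it is hard to compute, and for this reason Theorem \ref{thm:main} is a classification and not an algorithm.

\begin{question}
For which 4-manifolds can $\hG$ be replaced in Theorem \ref{thm:main} by the tower of quotients of $G$ by the lower central series of $N$?
\end{question}

\end{document}
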